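\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title{Hyperbolic space as a closed submanifold of\\ Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit smooth isometric embedding of the $n$-dimensional
hyperbolic space as a closed submanifold of $\R^{2n+3}$. The previous
bound for the embedding dimension was $6n-6$, whereas $2n-1$ dimensions
are needed even locally. The method also applies to a class of complete
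Einstein manifolds of negative Ricci curvature.
\end{abstract}

Let $\Hy^n$, $n\geq 2$, stand for the hyperbolic space of sectional
curvature $-1$. This paper deals with the classical problem of finding
the smallest Euclidean space $\R^N$ into which $\Hy^n$ can be
isometrically embedded. We determine that dimension up to a small
additive constant. All maps are of class $C^\infty$. By an
\emph{embedding} we mean an injective immersion that is a homeomorphism
onto its image. It is \emph{proper} precisely when the image is closed.

The known obstructions apply to all isometric immersions. Hilbert
\cite{Hi} proved in 1901 that there is none of $\Hy^2$ into $\R^3$.
Cartan \cite{Ca} showed that $N\geq 2n-1$ is necessary even locally, and
that equality forces the normal bundle to be flat. Together with a result
of Bolotov \cite{Bo}, this gives $N\geq 2n$ if the second fundamental
form is bounded; see also \cite{DOV2}. A recent preprint by Moore
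\cite{Mo}, on which we do not rely, states that $N\geq 2n$ always holds.

On the side of existence, Blanu\v sa \cite{Bl} found in 1955 injective
isometric immersions of $\Hy^2$ into $\R^6$ and of $\Hy^n$ into
$\R^{6n-5}$. In 1987, Henke and Nettekoven \cite{HN} realized $\Hy^n$ as
a graph in $\R^{6n-6}$, and we know of no later improvement for
embeddings. Fewer dimensions have been reached by giving up injectivity.
Rozendorn \cite{Ro} immersed $\Hy^2$ into $\R^5$ and Henke \cite{He}
immersed $\Hy^n$ into $\R^{4n-3}$. The recent theorem in \cite{OA} on
closed surfaces yields an immersion of $\Hy^2$ into $\R^4$ that factors
through a compact quotient. Thus, for embeddings, even the rate of growth
of the optimal dimension was only known to lie between $2n$ and $6n$.
\vspace{1ex}

Our main result shows that the local bound gives the correct rate.

\begin{theorem}\label{main}
For every $n\geq 2$ the following hold:
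\begin{itemize}
\item[(i)] There is an injective isometric immersion of $\Hy^n$ into
$\R^{2n+2}$.
\item[(ii)] There is a proper isometric embedding of $\Hy^n$ into
$\R^{2n+3}$.
\end{itemize}
In both cases the second fundamental form is bounded.
\end{theorem}

Hence the least dimension for an isometric embedding, proper or not, lies
between $2n-1$ and $2n+3$. With bounded second fundamental form it lies
between $2n$ and $2n+3$. The upper bound improves on \cite{HN} for every
$n\geq 3$, but not for $n=2$. We do not determine the exact value.

Let $\Q^N_{\tilde c}$ be the complete simply connected space form of
curvature $\tilde c$. Mirandola and Vit\'orio \cite{MV} embedded a class
of warped products that includes $\Hy^n$ into spheres of dimension $8n-5$
and into hyperbolic spaces of dimension $8n-7$. For $\Hy^n$ we have the
following.

\begin{theorem}\label{ball}
For every $n\geq 2$ and $\tilde c\in\R$, there is an isometric embedding
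of $\Hy^n$ into any given open geodesic ball of $\Q_{\tilde c}^{2n+4}$.
\end{theorem}

Our starting point is the way in which Dajczer, Onti and Vlachos
\cite{DOV1} realize Einstein warped products
$L^2\times_\varphi\Sf^{n-2}$ as rotational submanifolds. The warping
function is taken as one coordinate of the profile. The other coordinates
have to induce what is left of the metric of the base once $d\varphi^2$
has been subtracted. This requires $\|\nabla\varphi\|\leq 1$, and it is
shown there that, for this reason, no complete manifold of negative Ricci
curvature is obtained.

We use that construction twice, and each time avoid the restriction in a
different way. For part $(i)$ the orbits are products of small circles.
A circle is replaced by one of higher frequency before its radius becomes
too large. This replacement is Blanu\v sa's idea, but in \cite{Bl},
\cite{He}, \cite{HN} and \cite{MV} each coordinate has its own spare
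plane. Here a single spare plane is handed from one coordinate to the
next, and a single additional circle separates the points of a
horosphere. For part $(ii)$ the rotation takes place in the product of a
hyperbolic space with a line. There the warping function may grow
exponentially, and the linear factor provides a proper function.

The second step also applies to manifolds of non-constant curvature.
Among them are the complete Einstein manifolds
$\R^2\times_\varphi\Sf^{n-2}$ of negative Ricci curvature described in
Examples~$2$. Their Ricci flat counterparts have codimension two by
\cite{DOV1}.

\begin{theorem}\label{others}
The following hold:
\begin{itemize}
\item[(i)] Any rotationally symmetric metric
$dr^2+\psi^2(r)g_{\Sf^{n-1}}$ on $\R^n$, $n\geq 2$, whose sectional
curvature is nonpositive and bounded admits a proper isometric embedding
into $\R^{2n+3}$.
\item[(ii)] The Einstein manifolds $M^n$, $n\geq 4$, in Examples~$2$
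admit a proper isometric embedding into $\R^{2n+5}$, and no isometric
immersion into $\R^{2n-2}$.
\end{itemize}
\end{theorem}

\section{A class of isometric immersions}

In this section we introduce a family of isometric immersions of $\Hy^n$
into $\R^{2n+2}=\C^{n+1}$. The parameters will be chosen later on.

Fix a unit vector $c=(c_1,\ldots,c_n)\in\R^n$ and identify $\R^{n-1}$
with the hyperplane $c^\perp\subset\R^n$. Then $\Hy^n$ is
$\R\times c^\perp$ endowed with the metric
$$
dt^2+e^{2t}\|dx\|^2.
$$
Indices are read cyclically, with two different periods. For $j\in\Z$, we
write $y_j$ for the coordinate of $y\in\R^n$ whose index is congruent to
$j$ modulo $n$. We write $z_j$ for the coordinate of $z\in\C^{n+1}$ whose
index is congruent to $j$ modulo $n+1$.

Let $\beta\in C^\infty(\R)$ be a nondecreasing function such that
$\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1/2,+\infty)$, and set
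$$
\chi(t)=\sin\Big(\frac{\pi}{2}\beta(t-1/2)\Big)
\cos\Big(\frac{\pi}{2}\beta(t-n-1/2)\Big).
$$
Then $\chi\geq 0$ vanishes outside $(1/2,n+1)$ and equals one on
$[1,n+1/2]$. Since $\chi^2(t)+\chi^2(t+n)=1$ for $t\in[1/2,1]$, we have
\be\label{partition}
\sum_{l\in\Z}\chi^2(t-ln)=1\;\;\mbox{for any}\;\;t\in\R.
\ee

\noindent\textbf{Examples 1.} Given $\delta\geq 0$ and positive numbers
$\nu_j$, $j\in\Z$, define
$$
r_j(t)=\frac{e^t}{\nu_j}\chi(t-j)\;\;\;\mbox{and}\;\;\;
\epsilon(t)=\sum_{j\in\Z}\big(\delta^2\beta'(t-j)^2+r_j'(t)^2\big).
$$
We assume that
\be\label{small}
\epsilon\leq 1/3.
\ee
At most $n+1$ terms of the sum are nonzero at any point, and each $r_j$
has compact support. Thus \eqref{small} holds as soon as $\delta$ is
small and each $\nu_j$ is large enough. Set
\be\label{twist}
\vartheta(t)=\int_0^te^{-s}\sqrt{1-\epsilon(s)}\,ds
\;\;\;\mbox{and}\;\;\;y(t,x)=x+\vartheta(t)c\in\R^n.
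\ee
Let $b\in C^\infty(\R)$ be the nondecreasing function determined by
$b=\delta\beta$ on $[0,n+1]$ and $b(t+n+1)=b(t)+\delta$. We define
$f=(z_1,\ldots,z_{n+1})\colon\Hy^n\to\C^{n+1}$ by
\be\label{param}
z_k(t,x)=b(t-k)
+\sum_{j\equiv k\,({\rm mod}\,n+1)}r_j(t)e^{i\nu_jy_j(t,x)},
\;\;1\leq k\leq n+1.
\ee
The sums are locally finite, hence $f$ is smooth. For any $j\in\Z$ there
is a constant $C_j\in\R$ such that
\be\label{piece}
z_j=C_j+\delta\beta(t-j)+r_j(t)e^{i\nu_jy_j}
\;\;\mbox{if}\;\;j\leq t\leq j+n+1.
\ee

Formula \eqref{piece} describes the life of the $j$th circle. For
$t\in[j,j+1/2]$ its plane carries no circle, and the center is moved by
$\delta$. The circle appears for $t\in[j+1/2,j+1]$ and has radius
$e^t/\nu_j$ on the interval
$$
S_j=[j+1,j+n+1/2].
$$
It disappears for $t\in[j+n+1/2,j+n+1]$, while the circle $j+n$ takes
over the coordinate $y_j$. The vacated plane then receives the circle
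$j+n+1$, which belongs to the next coordinate $y_{j+1}$.

\begin{proposition}\label{isometric}
The maps in Examples $1$ are isometric immersions.
\end{proposition}

\proof The supports of $\beta'(t-j)$ and $r_j(t)$ have disjoint
interiors. Hence \eqref{piece} gives
$$
|dz_j|^2=\big(\delta^2\beta'(t-j)^2+r_j'(t)^2\big)dt^2
+e^{2t}\chi^2(t-j)\,dy_j^2
$$
if $j\leq t\leq j+n+1$. A given $t$ satisfies $j\leq t<j+n+1$ for exactly
$n+1$ consecutive integers $j$, one for each factor of $\C^{n+1}$. For
all other $j$ the right hand side vanishes. Adding up and using
\eqref{partition}, we obtain that the metric induced by $f$ is
\be\label{induced}
\epsilon(t)dt^2+e^{2t}\|dy\|^2.
\ee
Since $x\perp c$ and $\|c\|=1$, it follows from \eqref{twist} that
$$
e^{2t}\|dy\|^2=e^{2t}\|dx\|^2+(1-\epsilon(t))dt^2.
$$
Thus \eqref{induced} is the metric of $\Hy^n$.\qed
\vspace{2ex}

Notice that the part of $dt^2$ left over by the radii is not carried by
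an axis, as it would be for a rotational submanifold. It is carried by
the screw motion in \eqref{twist}, in the spirit of Bour's helicoidal
surfaces, and this costs no additional dimension.

The choice of $\delta$ and of the $\nu_j$ does not involve $c$. From now
on, once these numbers have been chosen, we take $c$ so that
\be\label{irrational}
c_1,\ldots,c_n\;\,\mbox{are linearly independent over}\;\,\mathbb{K},
\ee
where $\mathbb{K}\subset\R$ is the field generated by the $\nu_j$. This
is possible because $\mathbb{K}$ is countable. For instance, normalize
the vector $(1,\tau,\ldots,\tau^{n-1})$, where $\tau$ is transcendental
over $\mathbb{K}$.

\begin{lemma}\label{near}
Assume that $f(t,x)=f(t',x')$. If $t$ and $t'$ belong to the same
interval $S_j$, then $(t,x)=(t',x')$.
\end{lemma}

\proof By \eqref{piece}, on $S_j$ we have
$|z_j-C_j-\delta|=e^t/\nu_j$. Therefore $t=t'$.

It follows from \eqref{partition} that for each $1\leq k\leq n$ there is
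an integer $j(k)\equiv k$ modulo $n$ such that $r_{j(k)}(t)>0$. Comparing
the values of $z_{j(k)}$ at the two points yields
$$
x_k-x_k'=2\pi m_k/\nu_{j(k)},\;\;m_k\in\Z.
$$
Since $x-x'\perp c$, then $\sum_{k=1}^nc_km_k/\nu_{j(k)}=0$. Now
\eqref{irrational} gives that all $m_k$ vanish.\qed

\section{The injective case}

We now choose the parameters so that the construction repeats itself
after each unit of time.
\vspace{1ex}

\noindent{\it Proof of part $(i)$ of Theorem \ref{main}:}
Take $\delta>0$ such that $\delta^2\beta'^2\leq 1/6$, and let
$\nu_j=\nu e^j$. Then
$$
r_j(t)=r(t-j)\;\;\mbox{where}\;\;r(t)=\nu^{-1}e^t\chi(t).
$$
In particular, the function $\epsilon$ has period one. At most one of the
numbers $\beta'(t-j)$ is nonzero for a given $t$. Hence we can fix $\nu$
so large that \eqref{small} holds and $r<\delta/2$. By \eqref{param}, we
then have
\be\label{center}
|z_k(t,x)-b(t-k)|<\delta/2,\;\;1\leq k\leq n+1.
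\ee

Assume that $f(t,x)=f(t',x')$ with $t\leq t'$, and let $j$ be the integer
such that $j<t\leq j+1$. Suppose that $t'\geq j+3/2$. Then $[t,t']$
contains $[j+1,j+3/2]$. Taking $k\equiv j+1$ modulo $n+1$, we obtain
$$
b(t'-k)-b(t-k)\geq\delta,
$$
and this contradicts \eqref{center}. Therefore
$$
[t,t']\subset[j,j+3/2]\subset S_{j-1},
$$
where we used that $n\geq 2$. By Lemma \ref{near} the two points
coincide, and thus $f$ is injective.

The second fundamental form of $f$ is the Hessian of $f$ as a vector
valued function. Consider the orthonormal frame $E_0=\partial/\partial t$,
$E_l=e^{-t}v_l$, where $v_1,\ldots,v_{n-1}$ is an orthonormal basis of
$c^\perp$. Its connection coefficients are constant and $\|E_lf\|=1$.
Thus it suffices to bound the derivatives $E_lE_mf$. The phase
$\phi_j=\nu_jy_j$ in \eqref{piece} satisfies
$$
E_0\phi_j=\nu c_je^{j-t}\sqrt{1-\epsilon(t-j)}
\;\;\;\mbox{and}\;\;\;E_l\phi_j=\nu(v_l)_je^{j-t},\;\;l\geq 1.
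$$
These derivatives, as well as $r_j(t)$ and $\beta(t-j)$, belong to a
fixed finite family of smooth functions of $t-j\in[0,n+1]$. Hence
$E_lE_mz_j$ is bounded independently of $j$, and this concludes the
proof.\qed

\begin{remark}{\em The above immersion is not an embedding. In fact, it
maps each horosphere $t=\mbox{const.}$ onto an orbit of a group of
translations of a compact torus, and such an orbit is recurrent. This is
remedied in the next section with one more dimension.
}\end{remark}

\section{The proper case}

For $a>0$, let
$$
\Hy^m(a)=\{(X_0,X)\in\R\times\R^m:\|X\|^2-X_0^2=-a^2,\;X_0>0\}
$$
carry the metric induced by $\|dX\|^2-dX_0^2$, which has curvature
$-1/a^2$. After a homothety, part $(i)$ of Theorem \ref{main} gives for
$m\geq 2$ an injective isometric immersion
$f_a\colon\Hy^m(a)\to\R^{2m+2}$ with bounded second fundamental form.

We consider the manifold $M=\R^k\times\Sf^{q-1}$, $k\geq 2$, endowed with
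the metric
\be\label{metric}
dr^2+\psi^2(r)g_{\Sf^{k-1}}+\varphi^2(r)g_{\Sf^{q-1}},
\ee
where $(r,\omega)\in[0,+\infty)\times\Sf^{k-1}$ are polar coordinates on
$\R^k$. The function $\psi\in C^\infty(\R)$ is odd, positive for $r>0$
and satisfies $\psi'(0)=1$. The function $\varphi\in C^\infty(\R)$ is
even and positive. We also allow the second factor to be absent, in which
case we set $q=0$ and $\varphi=0$.

\begin{proposition}\label{rotational}
Assume that there is a constant $C\geq 1$ such that:
\begin{itemize}
\item[(a)] $|\psi'\varphi-\psi\varphi'|\leq\varphi$,
\item[(b)] $\psi'^2+\varphi'^2-1\leq C\psi^2$,
\item[(c)] $1+\varphi^2\leq C\psi^2$ for $r\geq 1$.
\end{itemize}
If $a^2C<1$, then there is an injective isometric immersion
$g\colon M\to\Hy^{k+q}(a)\times\R$ whose last coordinate is a proper
function. Consequently, the map
$$
F=(f_a\times{\rm id})\circ g\colon M\to\R^{2(k+q)+3}
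$$
is a proper isometric embedding.
\end{proposition}

\proof We look for $g$ in the form
\be\label{g}
g(r,\omega,\eta)
=\big((h(r),\psi(r)\omega,\varphi(r)\eta),\,w(r)\big),
\;\;\;h=\sqrt{a^2+\psi^2+\varphi^2},
\ee
where $\eta\in\Sf^{q-1}$. It induces the metric \eqref{metric} if and
only if $w'^2=W$, where
$$
W=1+h'^2-\psi'^2-\varphi'^2.
$$
Since $hh'=\psi\psi'+\varphi\varphi'$, Lagrange's identity gives
$$
h^2W=\psi^2+\varphi^2-(\psi'\varphi-\psi\varphi')^2
-a^2(\psi'^2+\varphi'^2-1).
$$
It follows from $(a)$ and $(b)$ that
\be\label{lower}
W\geq(1-a^2C)\frac{\psi^2}{h^2}\cdot
\ee

The function $W$ is smooth and even, and $W(0)=0$. Thus $W=r^2\mu$ where
$\mu$ is smooth and even. By \eqref{lower} and $\psi'(0)=1$, we have that
$\mu$ is positive everywhere. Hence
$$
w(r)=\int_0^rs\sqrt{\mu(s)}\,ds
$$
is a smooth even solution of $w'^2=W$ that is strictly increasing for
$r\geq 0$. Smooth even functions of $r$ are smooth on $\R^k$, and this
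applies to $h$, $\varphi$, $w$ and $\psi/r$. Therefore $g$ is smooth on
all of $M$, and by continuity it is isometric also at $r=0$.

The value of $w$ determines $r$, and then \eqref{g} determines the point
of $M$. Thus $g$ is injective. From $(c)$ and $a<1$ we obtain
$h^2\leq(1+C)\psi^2$ for $r\geq 1$. Then \eqref{lower} shows that $w'$ is
bounded away from zero for $r\geq 1$, and hence $w$ is a proper function
on $M$.

Finally, $F$ is an injective isometric immersion that has $w$ as its last
coordinate. Hence it is a proper map, and therefore an embedding.\qed
\vspace{2ex}

When $M=\Hy^n$, the map \eqref{g} is one of the rotation hypersurfaces of
constant curvature classified by Manfio and Tojeiro \cite{MT}.
\vspace{1ex}

\noindent{\it Proof of part $(ii)$ of Theorem \ref{main}:}
We apply Proposition \ref{rotational} with $k=n$, $q=0$ and
$\psi=\sinh r$. The assumptions hold for $C=1$. Thus any $0<a<1$ gives a
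proper isometric embedding $F\colon\Hy^n\to\R^{2n+3}$.

It remains to bound the second fundamental form. Setting
$\lambda=\sqrt{1-a^2}$, we have
$$
h^2=\cosh^2r-\lambda^2\geq a^2\;\;\;\mbox{and}\;\;\;
w'=\lambda\sinh r/h.
$$
Let $s(r)$ be the distance in $\Hy^n(a)$ to the center of rotation. Then
$a\sinh(s/a)=\sinh r$, and hence
$$
\coth(s/a)=h/\sinh r\;\;\;\mbox{and}\;\;\;s'=a\cosh r/h.
$$
The profile curve $(s,w)$ has unit speed. Therefore the principal
curvatures of the hypersurface $g$ are
$$
\frac{w'}{a}\coth(s/a)=\frac{\lambda}{a}\;\;\;\mbox{and}\;\;\;
\frac{w''}{s'}=\frac{a\lambda}{h^2}\leq\frac{\lambda}{a}\cdot
$$
Thus both $g$ and $f_a\times{\rm id}$ have bounded second fundamental
form, and so does their composition.\qed
\vspace{2ex}

Next we describe the Einstein manifolds in Theorem \ref{others}.
\vspace{1ex}

\noindent\textbf{Examples 2.} Given $n\geq 4$ and $\varphi_0>0$, set
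$\kappa=\varphi_0^{n-3}(1+\varphi_0^2)$ and let $\varphi$ be the solution
of
\be\label{second}
\varphi''=\varphi+\frac{n-3}{2}\kappa\varphi^{2-n},\;\;\;
\varphi(0)=\varphi_0,\;\;\varphi'(0)=0.
\ee
It is defined on all of $\R$, it is even and strictly convex, and it
satisfies
\be\label{first}
\varphi'^2=1+\varphi^2-\kappa\varphi^{3-n}.
\ee
Let $M^n=\R^2\times\Sf^{n-2}$ be endowed with the metric \eqref{metric}
for $\psi=\varphi'/\varphi''(0)$. This metric is complete. Equation
\eqref{first} is the condition for it to be Einstein with Ricci curvature
$-(n-1)$; see Section~1 of \cite{DOV1} or \S 9.118 of \cite{Be}. These
are the Riemannian anti-de Sitter Schwarzschild metrics.
\vspace{1ex}

\noindent{\it Proof of Theorem \ref{others}:}
For part $(i)$, the assumption on the curvature gives
$0\leq\psi''\leq C\psi$ for $r\geq 0$ and some $C\geq 1$. Hence
$\psi'\geq 1$ and $\psi\geq r$. Integrating
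$2\psi'\psi''\leq 2C\psi\psi'$ yields $\psi'^2-1\leq C\psi^2$. Thus
Proposition \ref{rotational} applies with $k=n$ and $q=0$.

For part $(ii)$, we verify the assumptions of Proposition
\ref{rotational} with $k=2$ and $q=n-1$. It follows from \eqref{second}
and \eqref{first} that $\varphi'/\varphi$ and $\varphi''/\varphi$ tend to
one as $r\to+\infty$. This gives $(c)$ for large $C$. It also shows that
the quotient $(\psi'^2+\varphi'^2-1)/\psi^2$ has a finite limit at
infinity. That quotient is continuous at $r=0$, since its numerator is
even and vanishes there. This gives $(b)$ for large $C$.

To prove $(a)$, set $\xi=\varphi_0/\varphi\in(0,1]$ and
$A=(n-1)(1+\varphi_0^2)/2$. From \eqref{second} and \eqref{first} we have
$$
\varphi_0\Big(\varphi''-\frac{\varphi'^2}{\varphi}\Big)=v(\xi)
\;\;\;\mbox{where}\;\;\;v(\xi)=A\xi^{n-2}-\xi.
$$
Hence
$$
\frac{\psi'\varphi-\psi\varphi'}{\varphi}=\frac{v(\xi)}{v(1)}\cdot
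$$
The function $v$ is convex on $[0,1]$ with $v(0)=0$ and $v(1)=A-1>0$, and
therefore $v\leq v(1)$. If $n\geq 5$, then $A\geq 2$ and
$v\geq-1\geq-v(1)$. If $n=4$, then $A\geq 3/2$ and
$v\geq-1/(4A)\geq-1/6\geq-v(1)$. This proves $(a)$. Since $k+q=n+1$, we
obtain a proper isometric embedding into $\R^{2n+5}$.

The curvature operator of \eqref{metric} is diagonal in any orthonormal
frame adapted to the factors. Its eigenvalues are
$$
-\frac{\psi''}{\psi},\;\;\;-\frac{\varphi''}{\varphi},\;\;\;
-\frac{\psi'\varphi'}{\psi\varphi}\;\;\;\mbox{and}\;\;\;
\frac{1-\varphi'^2}{\varphi^2}\cdot
$$
By \eqref{second} and \eqref{first}, all of them tend to $-1$ as
$r\to+\infty$. Thus $M^n$ has negative sectional curvature outside a
compact set. By a theorem of Otsuki \cite{Ot}, an $n$-dimensional
manifold of negative sectional curvature admits no isometric immersion
into $\R^{2n-2}$, even locally.\qed

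\section{The bounded case}

Inside a ball there is no room for the translations in \eqref{param}, nor
for the function $w$. We replace them by letting the radii tend to zero
and restricting the immersion to a hemisphere.
\vspace{1ex}

\noindent{\it Proof of Theorem \ref{ball}:}
Set $m=n+1\geq 3$. Any geodesic ball of $\Q_{\tilde c}^{2m+2}$ contains
an isometric copy of the ball $B=\{z\in\C^{m+1}:\|z\|<R\}$ endowed with
the metric
\be\label{curved}
\|dz\|^2+\frac{\tilde c\,\<z,dz\>^2}{1-\tilde c\,\|z\|^2},
\ee
for some $R>0$ such that $|\tilde c|R^2\leq 1/2$.

We use Examples $1$ with $m$ in place of $n$ and with $\delta=0$. Then
$|z_j|=r_j(t)$ for $j\leq t\leq j+m+1$, and $\|f\|^2=\sum_jr_j^2$ is a
positive function of $t$ alone. Take each $\nu_j$ so large that
\eqref{small} holds and $\|f\|<R$. Increasing $\nu_j$ successively for
$j>-m$, we may also assume that
\be\label{decay}
\max r_j<\frac{1}{j+m}\;\;\;\mbox{and}\;\;\;
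\max r_j<\frac{e^{l+1}}{\nu_l}\;\;\mbox{for}\;\;-m\leq l<j.
\ee
In particular, $\|f\|\to 0$ as $t\to+\infty$.

The second term in \eqref{curved} pulls back to
$\tilde\epsilon(t)dt^2$, where
$$
\tilde\epsilon=\frac{\tilde c\,\big(\sum_jr_jr_j'\big)^2}
{1-\tilde c\sum_jr_j^2}\cdot
$$
The Cauchy--Schwarz inequality gives $|\tilde\epsilon|\leq\epsilon$, and
thus $\epsilon+\tilde\epsilon\leq 2/3$. We replace $\epsilon$ by
$\epsilon+\tilde\epsilon$ in the definition \eqref{twist} of $\vartheta$.
The proof of Proposition \ref{isometric} then shows that
$f\colon\Hy^m\to B$ is isometric for the metric \eqref{curved}. Lemma
\ref{near} remains valid, since its proof does not depend on the choice
of $\vartheta$.

We claim that $f$ is injective on the region $t\geq 0$. Assume that
$f(t,x)=f(t',x')$ with $0\leq t\leq t'$. Let $l\geq-m$ be the integer
such that
$$
l+m-1/2<t\leq l+m+1/2.
$$
Since $m\geq 3$, then $t$ belongs to both $S_l$ and $S_{l+1}$. Suppose
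that $t'\notin S_{l+1}$. Then $t'>l+m+1$, and hence $r_j(t')=0$ for all
$j\leq l$. We obtain from \eqref{decay} that
$$
\max_k|z_k(t',x')|=\max_{j>l}r_j(t')<\frac{e^{l+1}}{\nu_l}
\leq r_l(t)=|z_l(t,x)|,
$$
which is a contradiction. Thus $t,t'\in S_{l+1}$, and the claim follows
from Lemma \ref{near}.

Now consider
$$
\Sigma=\{(t,x)\in\Hy^m:\|x\|^2+e^{-2t}=1\}.
$$
This is a hemisphere in the half-space model with height $e^{-t}$. Hence
it is a totally geodesic hypersurface isometric to $\Hy^n$. The function
$t$ is nonnegative and proper on $\Sigma$. Therefore $f|_\Sigma$ is
injective, it never vanishes, and it tends to zero at infinity. It
follows that $f|_\Sigma$ is a proper injective immersion into
$B\smallsetminus\{0\}$, and hence an embedding into $B$. Since
$2m+2=2n+4$, this concludes the proof.\qed
\vspace{2ex}

\noindent\emph{Problem:} Theorem \ref{main} leaves open whether $\Hy^n$,
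$n\geq 3$, admits a proper isometric embedding into $\R^N$ for $N=2n$,
$2n+1$ or $2n+2$.

\end{document}
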